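\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\reg}[1]{{#1}_{\sf reg}}

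\title{Conical symplectic singularities with torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify symplectic torus actions on conical symplectic singularities, for tori of any rank. Such a cone is determined by a polarized crepant partial resolution of its Hamiltonian reduction together with a multi-arrangement of hyperplanes, and all such data occur, subject to one linear condition. Earlier classifications required a torus of half the dimension of the cone. When the rank is one less, our data are expressed by an ADE root system. As an application we solve Beauville's problem, the classification of isolated symplectic singularities with trivial local fundamental group, for four-dimensional cones with a symplectic $\C^*$-action.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Symplectic singularities were introduced by Beauville in 2000 \cite{Be}. Finite quotients produce a great many of them, so he singled out the isolated singularities with trivial local fundamental group as the class to understand first. For two decades the only known members were closures of minimal nilpotent orbits. Others were then found by Bellamy, Bonnaf\'e, Fu, Juteau, Levy and Sommers \cite{BBFJLS}, by Namikawa \cite{NaIso}, by Berry \cite{Ber}, and among Coulomb branches \cite{BLSS}. The classification is open already in dimension four. Recent work on Kaledin's conjecture \cite{XZ,Od} shows that symplectic singularities are locally cones, and we deal with cones throughout.

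In real symplectic geometry, classifications usually rest on a large torus of symmetries. The {\em complexity} of an action is half the dimension of the space minus the rank of the torus. Complexity zero was treated by Delzant \cite{De} and by Karshon and Lerman \cite{KL}, and tall spaces of complexity one by Karshon and Tolman \cite{KT}. The holomorphic classifications known to us all concern complexity zero. Losev \cite{Lo} handled Stein manifolds. Namikawa \cite{NaI,NaII} proved that a cone of complexity zero with a projective symplectic resolution is hypertoric, a case of a conjecture of Arbo and Proudfoot \cite{AP}. Our subject is positive complexity.

We take our method from Wolbert's classification of real symplectic toric cones \cite{Wo}, which builds on \cite{KL}. There a cone is replaced by a principal bundle over its orbit space, and is recovered from the bundle by cutting along walls. The bundles are compared locally and then glued. In general they have two invariants, a Chern class and a horizontal class, but homogeneity removes the second. We show that this scheme works in the holomorphic category in every complexity. The role of the bundle is played by a semistable locus.

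Fix an algebraic torus $T$ of rank $n\geq 1$, with character lattice $M$ and cocharacter lattice $N$. Fix also $\theta\in M_\R$ lying in no rational hyperplane, and let $N^+$ be the set of primitive $a\in N$ with $\langle\theta,a\rangle>0$. A {\em symplectic $T$-cone} is a conical symplectic singularity $X$ with an effective symplectic action of $T$ that commutes with the scaling (Definition \ref{d:cone}). It has a homogeneous moment map $\mu$. A {\em reduction datum} (Definition \ref{d:datum}) is a triple $(V,c,m)$ in which
\begin{itemize}
\item $V$ is a projective crepant partial resolution of a conical symplectic singularity $Y$;
\item $c:M\to\Cl(V)$ is a homomorphism with $\Q$-Cartier values, and $c(\theta)$ is ample;
\item $m:N^+\to\Z_{\geq0}$ has finite support;
\item no $\lambda\neq0$ in $\ker c$ is orthogonal to all of $\supp m$.
\end{itemize}

\begin{thm}\label{t:main}
Isomorphism classes of symplectic $T$-cones $X$ are in bijection with isomorphism classes of reduction data $(V,c,m)$. Here $Y=\mu^{-1}(0)/\!/T$, the variety $V=\mu^{-1}(0)/\!/_\theta T$ has dimension $\dim X-2n$, and $c$ is the Chern class of the quotient map onto $V$. The function $m$ gives the multiplicities of the walls $a^\perp\subset\ft^*$.
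\end{thm}

We do not assume that $X$ has a symplectic resolution, and the weight of the symplectic form is arbitrary. The closest earlier work concerns existence. The quotient of our bundle is a twistor deformation of $V$ in the sense of Kaledin \cite{Ka2} and Namikawa \cite{NaFlops}. Gannon \cite{Ga} proved that the affine closure of $T^*(G/U)$, which reduces to the nilpotent cone, is symplectic. Bellamy and Gannon \cite{BG} describe a construction of Bellamy, Craw and Schedler, the Hamiltonian Cox space, that attaches one such space to each $Y$. Theorem \ref{t:main} says that every $X$ arises from its reduction, and in exactly one way.

In complexity one, $Y$ is a Kleinian singularity $\C^2/\Gamma$ and the answer is combinatorial. Let $\Delta$ be the Dynkin diagram of $\Gamma$, which is empty if $\Gamma=1$. Let $\alpha_i$ be its simple roots and $\Lambda$ its weight lattice. For $J\subset\Delta$ put $\Lambda_J=\Lambda/\langle\alpha_j:j\in J\rangle$. Call $L\in\Lambda_J\otimes\R$ {\em positive} if its representative orthogonal to the $\alpha_j$, $j\in J$, pairs positively with every $\alpha_i$, $i\notin J$.

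\begin{cor}\label{c:one}
Symplectic $T$-cones of complexity one with reduction $Y=\C^2/\Gamma$ are classified by triples $(J,c,m)$. Here $J\subset\Delta$, the homomorphism $c:M\to\Lambda_J$ has $c(\theta)$ positive, and $m$ is as above. Triples are taken modulo the symmetries of $\Delta$ induced by graded symplectic automorphisms of $Y$.
\end{cor}

For $T=\C^*$ we take $\theta=1$. A four-dimensional cone is then given by $J$, a positive class $L=c(1)$, and an integer $m\geq0$ which must be nonzero if $J=\Delta$.

\begin{thm}\label{t:beauville}
Let $X$ be the four-dimensional symplectic $\C^*$-cone with data $(\Delta,J,L,m)$.
\begin{enumerate}
\item $X\setminus\{0\}$ is smooth if and only if $m\leq1$ and each component of $J$ is a chain $j_1,\ldots,j_r$ for which $\sum_k k\,(L,\alpha_{j_k})$ is prime to $r+1$.
\item In that case, $X\setminus\{0\}$ is simply connected if and only if all of the following hold: $\Lambda_J$ is torsion free; $(\Delta,J)$ is not $E_8$ with $J$ the complement of the trivalent vertex; and $m=1$ or $L$ is primitive.
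\end{enumerate}
\end{thm}

This settles Beauville's problem in dimension four for cones with a symplectic $\C^*$-action. It says nothing about cones without one.

Section \ref{s:review} collects the results that we quote. Part I proves Theorem \ref{t:main}, and Part II proves Corollary \ref{c:one} and Theorem \ref{t:beauville}. An appendix records a computation with invariant valuations.
\\

\noindent{\bf Notation and Conventions:} Varieties are over $\C$. An open subset is {\em big} if its complement has codimension at least two. A {\em graded variety} is a variety with a $\C^*$-action whose weights have been divided by a fixed positive integer, so that degrees are rational. We write $\Eu$ for its Euler field, and call subsets and divisors {\em conical} if they are stable under the action. Symplectic forms on graded varieties always have degree $1$. An affine graded variety is {\em positively graded} if all nonconstant homogeneous functions have positive degree; it then has a vertex $0$. When $T$ acts on a graded algebra $R$, we write $R_\lambda$ for the part of weight $\lambda\in M$ and $R_{\lambda,d}$ for its part of degree $d$. In that setting ``homogeneous'' refers to both gradings.
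\\

\noindent{\bf Glossary of spaces:}
\begin{itemize}
\item $X=\Spec R$ is a symplectic $T$-cone, and $B=\Spec R_0$ is its quotient.
\item $X^\circ$ is the $\theta$-semistable locus, $R^\circ=\cO(X^\circ)$, and $B^\circ=X^\circ/T$.
\item $Z\subset X^\circ$ is the zero scheme of $\mu$, $V=Z/T$, and $Y=\Spec\cO(V)$.
\item $H_a\subset B^\circ$ is the zero scheme of the component $\mu^a$ of $\mu$.
\end{itemize}

\section{Symplectic varieties}\label{s:review}

This section lists the outside results used below. A normal variety with a symplectic form $\omega$ on its smooth locus is a {\sf symplectic variety} if $\omega$ extends to a regular form on a resolution. The form determines a Poisson bracket on the whole variety, and its top power trivializes the canonical sheaf.

\begin{thm}[{\cite[Theorem 6]{NaExt}, \cite[Corollary 5.24]{KM}}]\label{t:criterion}
For a normal variety with trivial canonical sheaf, having rational, canonical or klt singularities are equivalent conditions. If the smooth locus carries a symplectic form, they hold exactly when the variety is symplectic.
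\end{thm}

Call a variety {\sf admissible} if it has canonical singularities and trivial canonical sheaf, and is projective and birational over an affine variety.

\begin{thm}\label{t:mmp}
Let $V$ be admissible.
\begin{enumerate}
\item If $D$ is a Weil divisor that is zero, or $\Q$-Cartier and ample, then $H^i(V,\cO(D))=0$ for $i>0$.
\item If $D$ is a homomorphism from $M$ to the Weil divisors of $V$ and $\sigma\subset M_\R$ is a rational polyhedral cone, then $\bigoplus_{\lambda\in\sigma\cap M}H^0(V,\cO(D(\lambda)))$ is finitely generated.
\end{enumerate}
\end{thm}

Part (1) is Kawamata--Viehweg vanishing \cite[Theorem 1-2-5]{KMM}. Part (2) follows from \cite[Corollaries 1.1.9 and 1.3.2]{BCHM}, because a small $\Q$-factorialization of $V$ is of Fano type over the affine base.

\begin{thm}\label{t:tools}
\leavevmode
\begin{enumerate}
\item A good quotient by $T$ of a variety with rational singularities has rational singularities \cite{Bo}.
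\item On a klt variety, a $1$-form that is regular on the smooth locus is regular on every resolution \cite[Theorem 1.4]{GKKP}.
\item If $H$ is a normal klt Cartier divisor in a klt variety $B$, then $(B,H)$ is plt \cite[Theorem 5.50]{KM}.
\item A symplectic variety is a finite union of smooth, locally closed, symplectic Poisson subvarieties, its symplectic leaves \cite{Ka1}.
\end{enumerate}
\end{thm}

By Artin approximation, smoothness, normality and rationality of singularities can be read from completed local rings. We combine this with the following observation.

\begin{rem}\label{r:vertex}
Let $B^\circ$ be a graded variety with a graded projective morphism to a positively graded affine variety $B$. Then each nonempty closed conical subset of $B^\circ$ meets the fibre over the vertex, since its image in $B$ is closed and conical.
\end{rem}

\part{Classifying symplectic $T$-cones}

Section \ref{s:cones} defines the two sides of the correspondence. Section \ref{s:thick} shows by a gluing argument that a pair $(V,c)$ determines a unique formal Hamiltonian $T$-space. Section \ref{s:bundles} identifies this formal space with the completion of the semistable locus $X^\circ$, and recovers $\cO(X^\circ)$ from it. Section \ref{s:walls} recovers $X$ from $X^\circ$ and the walls. Section \ref{s:data} reverses these steps.

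\section{Symplectic $T$-cones}\label{s:cones}

\begin{defn}\label{d:cone}
A {\sf symplectic $T$-cone} is a positively graded affine symplectic variety $X=\Spec R$ with an effective action of $T$ preserving $\omega$ and the grading. To {\sf twist} the grading by $b\in N_\Q$ is to add $\langle\lambda,b\rangle$ to the degrees in $R_\lambda$. An {\sf isomorphism} of symplectic $T$-cones is a $T$-equivariant symplectic isomorphism that preserves the gradings up to a twist.
\end{defn}

As in \cite{Wo}, homogeneity provides a primitive $\eta=\iota_{\Eu}\omega$ of $\omega$ and a moment map $\mu^\xi=\eta(\xi_X)\in R_{0,1}$, for $\xi\in\ft$. It is the only moment map of degree one, and twisting does not change it. We choose signs so that
\begin{equation}\label{eq:moment}
\{\mu^\xi,f\}=\langle\lambda,\xi\rangle f\qquad\text{for $f$ of weight }\lambda .
\end{equation}

\begin{lemma}\label{l:free}
An effective symplectic action of $T$ on a symplectic variety is free on a big open subset.
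\end{lemma}

\begin{proof}
Only finitely many subgroups occur as stabilizers. The fixed set of a nontrivial one in the smooth locus is a proper symplectic submanifold, so it has codimension at least two.
\end{proof}

\begin{lemma}\label{l:weights}
For a symplectic $T$-cone, $R_\lambda\neq0$ for all $\lambda\in M$. Hence $\C(X)^T$ is the fraction field of $R_0$.
\end{lemma}

\begin{proof}
Suppose that all weights of $R$ lie in a half-space $\langle\cdot,b\rangle\geq0$, with $b\in N$ primitive. The divisorial valuation attached to $b$ in Lemma \ref{l:val}(1) is nonnegative on $R$, and the top power of $\omega$ has a pole along it. This is impossible, as $X$ is canonical. So the monoid of weights spans $M_\R$ as a cone, and is therefore a group. It is all of $M$ since the action is effective. Finally, an invariant rational function is a ratio of two elements of some $R_\lambda$, and we can multiply both by a nonzero element of $R_{-\lambda}$.
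\end{proof}

\begin{defn}\label{d:datum}
A {\sf reduction datum} $(V,c,m)$ consists of
\begin{itemize}
\item a graded symplectic variety $V$, projective and birational over the positively graded affine variety $Y=\Spec\cO(V)$;
\item a homomorphism $c:M\to\Cl(V)$ with $\Q$-Cartier values such that the real class $c(\theta)$ is ample; and
\item a finitely supported function $m:N^+\to\Z_{\geq0}$,
\end{itemize}
such that
\begin{equation}\label{eq:nd}
c(\lambda)=0\ \text{ and }\ \langle\lambda,a\rangle=0\text{ for all }a\in\supp m\quad\Longrightarrow\quad\lambda=0 .
\end{equation}
Two data are {\sf isomorphic} if they have the same $m$ and some graded symplectic isomorphism of the varieties matches the homomorphisms $c$.
\end{defn}

Note that $V$ is admissible. The form on $V$ descends to $\reg{Y}$, so $Y$ is a conical symplectic variety and $V\to Y$ is crepant.

\section{Symplectic thickenings}\label{s:thick}

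In this section $V$ is an admissible graded symplectic variety whose only global units are constants, and $c:M\to\Cl(V)$ has $\Q$-Cartier values. Lift $c$ to a homomorphism $D$ into the conical Weil divisors and put
\[Z=\Spec_V\bigoplus_{\lambda\in M}\cO_V(D(\lambda)).\]
This is a normal graded $T$-variety, and a principal $T$-bundle over $\reg{V}$. Two choices of $D(\lambda)$ differ by the divisor of a homogeneous function. So $Z$ depends only on $c$, up to a twist of its grading.

A {\sf chart} is a conical affine open set $W\subset V$ such that $\cO(Z|_W)$ contains homogeneous units $\bar u_1,\ldots,\bar u_n$ whose weights $\lambda_1,\ldots,\lambda_n$ form a basis of $M_\Q$. Charts cover $V$, and an intersection of two charts is a chart. We write $\xi_1,\ldots,\xi_n$ for the dual basis and $\mu_j=\mu^{\xi_j}$.

Consider an $M\times\Q$-graded Poisson algebra $A$, with bracket of bidegree $(0,-1)$ and a linear map $\mu:\ft\to A_{0,1}$ satisfying \eqref{eq:moment}. Let $I$ be the ideal generated by $\mu$. We call $A$ a {\sf complete Hamiltonian algebra} if each $A_{\lambda,d}$ is complete and separated for the filtration by powers of $I$. For a bigraded algebra $S$, the symbol $S[[\mu]]$ denotes the span of the homogeneous power series in $\mu_1,\ldots,\mu_n$.

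\begin{defn}
A {\sf thickening} over a conical open set $U\subset V$ is a sheaf $\cA$ of bigraded Poisson algebras on the conical open subsets of $U$, with a map $\mu:\ft\to\cA_{0,1}(U)$, such that $\cA(W)$ is a complete Hamiltonian algebra for each chart $W\subset U$. It comes with identifications $\cA(W)/I=\cO(Z|_W)$, compatible with restriction and with the Poisson bracket in weight zero. {\sf Isomorphisms} of thickenings preserve all of this structure, so they induce the identity on $\cO_Z$.
\end{defn}

We begin with a formal version of the Darboux--Weinstein splitting.

\begin{lemma}\label{l:darboux}
Let $A$ be a complete Hamiltonian algebra. Suppose that $A/I$ contains homogeneous units $\bar u_1,\ldots,\bar u_n$ whose weights form a basis of $M_\Q$. Then they have homogeneous lifts $u_j$ with $\{u_i,u_j\}=0$. Their Poisson centralizer $S$ maps isomorphically onto $A/I$, and $A=S[[\mu]]$.
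\end{lemma}

\begin{proof}
Any homogeneous lifts $u_j$ are units, by completeness. The operator $\partial_j=u_j^{-1}\{\cdot,u_j\}$ is a derivation of the product and of the bracket. It has bidegree $(0,-1)$, and $\partial_j\mu_i=\delta_{ij}$. Hence
\[p_j(f)=\sum_{k\geq0}\frac{(-\mu_j)^k}{k!}\,\partial_j^kf\]
converges. It defines a ring homomorphism onto $\ker\partial_j$ with $p_j(f)\equiv f$ modulo $I$.

For $r=1,\ldots,n-1$ in turn, replace $u_j$ by $p_r(u_j)$ for all $j>r$. After this step $u_r$ commutes with every later $u_j$. The relations obtained earlier survive, since for $i<r$ the operator $\partial_i$ commutes with $\partial_r$ and kills $\mu_r$.

At the end all the $u_j$ commute, so all the $\partial_j$ commute. Then $p=p_1\cdots p_n$ is a ring retraction onto $S=\bigcap_j\ker\partial_j$ with kernel $I$. Taylor's formula $f=\sum_\beta\mu^\beta p(\partial^\beta f)/\beta!$ gives $A=S[[\mu]]$.
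\end{proof}

\begin{lemma}\label{l:local}
Over a chart $W$ there is a thickening, unique up to isomorphism. It is the completion along $\mu=0$ of a symplectic structure on $Z|_W\times\ft^*$.
\end{lemma}

\begin{proof}
The normal domain $S=\cO(Z|_W)$ is finite over $\cO(W)[\bar u_1^{\pm1},\ldots,\bar u_n^{\pm1}]$, and the extension is \'etale over $\reg{W}$. So the bracket of $\cO(W)$ extends in exactly one way to a bracket on $S$ for which the $\bar u_j$ are central. This bracket is $T$-invariant and has degree $-1$. Extend it to $S[\mu]$ by \eqref{eq:moment}. Then $\Spec S[\mu]$ is a finite cover of $W\times T^*(\C^*)^n$, \'etale in codimension one. It is therefore canonical, and hence symplectic. Its completion is a thickening.

Conversely, Lemma \ref{l:darboux} writes any thickening over $W$ as $S[[\mu]]$, where the $\bar u_j$ are central in $S$. The bracket must then be the one just described. Using the same lifts $u_j$ on smaller charts shows that this is an isomorphism of sheaves.
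\end{proof}

\begin{lemma}\label{l:aut}
Let $\cA$ be a thickening over a chart $W$, and put $A=\cA(W)$. Each automorphism of $\cA$ equals $\exp\{h,\cdot\}$ for a unique $h\in I^2\cap A_{0,1}$, and each such $h$ occurs. The subgroups $G_k$ given by $h\in I^k$, for $k\geq2$, form a complete central filtration. The quotient $G_k/G_{k+1}$ is canonically the degree one part of $\Sym^k\ft\otimes\cO(W)$.
\end{lemma}

\begin{proof}
If $h\in I^k$ has weight zero, it commutes with $\mu$, and $\{h,I^r\}\subset I^{r+k-1}$. So for $k\geq2$ the exponential converges to an automorphism.

Conversely, let $\varphi$ be an automorphism. As $\varphi-1$ maps $I^r$ into $I^{r+1}$, the series $\zeta=\log\varphi$ converges. It is a derivation of the product and the bracket, with $\zeta(\mu)=0$ and $\zeta(A)\subset I$. Write $A=S[[\mu]]$ as in Lemma \ref{l:darboux}, so that $\partial_j=\partial/\partial\mu_j$, and put $g_j=\zeta(u_j)/u_j\in I\cap A_{0,0}$. Applying $\zeta$ to $\{u_i,u_j\}=0$ gives $\partial_jg_i=\partial_ig_j$. Hence there is a unique $h\in I^2\cap A_{0,1}$ with $\partial_jh=g_j$ for all $j$.

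The derivation $\zeta-\{h,\cdot\}$ kills every $u_j$ and $\mu_j$. It therefore preserves $S$, and it maps $S$ into $S\cap I=0$. So it vanishes, and $\varphi=\exp\{h,\cdot\}$. The construction of $h$ commutes with restriction to smaller charts.

For the last statements, note that in weight zero $\{I^k,I^l\}\subset I^{k+l}$, and apply the Baker--Campbell--Hausdorff formula.
\end{proof}

The next proposition is the analogue of the vanishing of the horizontal class in \cite{Wo}: there is no invariant besides $c$. Its proof is the usual obstruction argument, as in \cite{KV,NaFlops}.

\begin{prop}\label{p:thick}
There is a thickening over $V$, and it is unique up to isomorphism.
\end{prop}

\begin{proof}
Cover $V$ by finitely many charts $W_i$. By Theorem \ref{t:mmp}(1), the \v{C}ech complex of $\Sym^k\ft\otimes\cO_V$ for this cover has no higher cohomology, in any degree of the grading.

Using Lemma \ref{l:local}, choose thickenings over the $W_i$ and isomorphisms $\varphi_{ij}=\varphi_{ji}^{-1}$ on overlaps. Suppose that all $\varphi_{ij}\varphi_{jl}\varphi_{li}$ lie in $G_k$, as they do for $k=2$. Their classes in the central quotient $G_k/G_{k+1}$ form a $2$-cocycle, which is a coboundary. So after changing the $\varphi_{ij}$ by elements of $G_k$, the triple products lie in $G_{k+1}$. These changes converge as $k\to\infty$, and in the limit the local thickenings glue.

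Given two thickenings over $V$, choose isomorphisms $\varphi_i$ between them over the $W_i$. If all $\varphi_i^{-1}\varphi_j$ lie in $G_k$, their classes form a $1$-cocycle. This is again a coboundary, and the same procedure yields a global isomorphism.
\end{proof}

\section{Homogeneous symplectic bundles}\label{s:bundles}

\begin{defn}\label{d:bundle}
A {\sf homogeneous symplectic bundle} is a graded symplectic variety $X^\circ$ with an effective action of $T$ preserving $\omega$ and the grading, such that
\begin{itemize}
\item stabilizers are finite, and there is a geometric quotient $\pi:X^\circ\to B^\circ$ with $\pi$ affine; and
\item $B^\circ$ is projective and birational over $B=\Spec\cO(B^\circ)$, which is positively graded.
\end{itemize}
\end{defn}

As before, $\mu^\xi=\eta(\xi_{X^\circ})$ is a moment map. Let $Z\subset X^\circ$ and $V\subset B^\circ$ be its zero schemes, so that $V=Z/T$. Since $V$ contains the fibre over the vertex of $B$, Remark \ref{r:vertex} shows that every nonempty closed conical $T$-stable subset of $X^\circ$ meets $Z$.

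Orbits in $X^\circ$ are closed and have finite stabilizers. So $B^\circ$ is covered by conical affine open sets $W$ such that $\cO(\pi^{-1}W)$ contains homogeneous units whose weights form a basis of $M_\Q$. We call these sets charts too.

\begin{prop}\label{p:bundle}
Let $X^\circ$ be a homogeneous symplectic bundle, and put $R^\circ=\cO(X^\circ)$.
\begin{enumerate}
\item $B^\circ$ is admissible, and $\pi_*\cO_{X^\circ}=\bigoplus_\lambda\cO(\mathcal D(\lambda))$ for a homomorphism $\mathcal D$ from $M$ to the Weil divisors of $B^\circ$.
\item The completion of $X^\circ$ along $Z$ is locally isomorphic to that of $Z\times\ft^*$, compatibly with $T$ and $\mu$.
\item $V$ is a graded symplectic variety of dimension $\dim X^\circ-2n$. It is projective and birational over $Y=\Spec\cO(V)$, and $\cO(V)=R^\circ_0/(\mu)$. The variety $Z$ arises as in Section \ref{s:thick} from a homomorphism $c:M\to\Cl(V)$ with $\Q$-Cartier values.
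\item The completion of $X^\circ$ along $Z$ is a thickening $\cA$, and $R^\circ=\cA(V)$.
\item For $a\in N^+$, the zero scheme $H_a\subset B^\circ$ of $\mu^a$ is a prime divisor, and $(B^\circ,H_a)$ is plt.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{l:free}, $\pi$ is a principal bundle over a big open set, whose preimage is also big. As $X^\circ$ is normal, this gives $\mathcal D$. Contracting the top power of $\omega$ with a basis of $\ft$ gives a nowhere vanishing top form on a big open subset of $B^\circ$. Now apply Theorems \ref{t:tools}(1) and \ref{t:criterion}.

(2) Over a chart, complete each homogeneous component of $\cO(\pi^{-1}W)$ and apply Lemma \ref{l:darboux}. This gives compatible isomorphisms modulo all powers of $I$.

(3) By (2), $Z$ is normal with rational singularities, and $T$ acts freely on a big open subset of $\reg{Z}$, along which $X^\circ$ is smooth. Taking invariants, $B^\circ$ is formally $V\times\ft^*$ along $V$. So $V$ is normal with rational singularities. Symplectic reduction gives it a symplectic form of degree one on a big open set. Hence its components are symplectic varieties.

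The Koszul complex of $\mu$ on $B^\circ$ resolves $\cO_V$, and $H^{i}(B^\circ,\cO)=0$ for $i>0$. So the Koszul complex of $\mu$ on $R^\circ_0$, which lives in nonpositive degrees, computes $H^*(V,\cO_V)$. It follows that $\mu$ is a regular sequence in $R^\circ_0$ and that $\cO(V)=R^\circ_0/(\mu)$. This ring is positively graded, so $V$ is connected. Also $\dim Y=\dim B-n=\dim V$. The projective morphism $V\to Y$ has connected fibres and is therefore birational.

Finally, $Z$ is normal and is a principal bundle over a big open subset of $V$. This gives $c$, and the units on charts show that its values are $\Q$-Cartier.

(4) The first claim follows from (3). For the second, $R^\circ_\lambda=H^0(B^\circ,\cO(\mathcal D(\lambda)))$ is a finitely generated graded $R_0^\circ$-module. By the theorem on formal functions, its $\mu$-adic completion is the space of sections on the formal neighbourhood of $V$. The degrees in $R^\circ_\lambda$ are bounded below and $\mu$ has degree one. So completion does not change the homogeneous components.

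(5) Along $V$, the scheme $H_a$ is formally $V\times a^\perp$. By Remark \ref{r:vertex}, $H_a$ is then normal with rational singularities everywhere, and each of its components meets the connected set $V$. So it is a prime Cartier divisor. Its canonical sheaf is trivial by adjunction, so it is klt. Apply Theorem \ref{t:tools}(3).
\end{proof}

Now let $X$ be a symplectic $T$-cone. For $x\in X$, let $\sigma_x\subset M_\R$ be the cone spanned by the weights of the eigenfunctions that do not vanish at $x$. There are finitely many such cones, and they are rational. So $\theta$ lies on the boundary of none of them. Put
\[X^\circ=\{x\in X:\theta\in\sigma_x\}.\]
For every rational $\theta'$ near $\theta$, this is both the semistable and the stable locus of geometric invariant theory. By Lemma \ref{l:weights} it is nonempty, and its quotient $B^\circ$ is birational over $B=\Spec R_0$. Since $B$ is normal, $\cO(B^\circ)=R_0$. Thus $X^\circ$ is a homogeneous symplectic bundle. The classes $\mathcal D(\theta')$ are ample, so $c(\theta)$ is ample on $V$.

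\section{Cutting along walls}\label{s:walls}

Let $X^\circ$ be a homogeneous symplectic bundle and let $a\in N^+$. By Proposition \ref{p:bundle}(5) and Lemma \ref{l:free}, the divisor of $\mu^a$ on $X^\circ$ is prime. Let $\nu_a$ be its valuation. For $k\in\Z$ define an automorphism $\tau$ of $\C(X^\circ)$ by $\tau(f)=(\mu^a)^{k\langle\lambda,a\rangle}f$ for $f$ of weight $\lambda$. Put $\nu_{a,k}=\nu_a\circ\tau$, so that
\[\nu_{a,k}(f)=\nu_a(f)+k\langle\lambda,a\rangle\qquad\text{for $f$ of weight }\lambda.\]

\begin{lemma}\label{l:shear}
The form $\omega$ is regular and nondegenerate along the divisorial valuation $\nu_{a,k}$.
\end{lemma}

\begin{proof}
It suffices to show that $\tau$ preserves the bracket. Let $f,f'$ have weights $\lambda,\lambda'$. Put $\ell=\mu^a$, $p=k\langle\lambda,a\rangle$ and $p'=k\langle\lambda',a\rangle$. By \eqref{eq:moment},
\[\{\ell^pf,\ell^{p'}f'\}=\ell^{p+p'}\{f,f'\}+\ell^{p+p'-1}ff'\big(p\langle\lambda',a\rangle-p'\langle\lambda,a\rangle\big),\]
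and the last term is zero.
\end{proof}

For a finitely supported $m:N^+\to\Z_{\geq0}$, the {\sf cut} of $X^\circ$ by $m$ is the ring
\begin{equation}\label{eq:cut}
\{f\in R^\circ:\nu_{a,m(a)}(f)\geq0\text{ for all }a\}=\bigoplus_{\lambda\in M}\ \prod_{a\in N^+}(\mu^a)^{m(a)\max(0,-\langle\lambda,a\rangle)}\cdot R^\circ_\lambda .
\end{equation}
This replaces the symplectic cut of \cite{KL,Wo}. It is an algebraic counterpart of the hyperk\"ahler modification of Dancer and Swann \cite{DS}. The cut determines $m$, because $\nu_a$ has a finite minimum on each nonzero module $R^\circ_\lambda$.

\begin{prop}\label{p:walls}
Let $X=\Spec R$ be a symplectic $T$-cone with semistable locus $X^\circ$. Each prime divisor of $X$ that misses $X^\circ$ has valuation $\nu_{a,k}$ for some $a\in N^+$ and $k>0$. Consequently $R$ is the cut of $X^\circ$ by a unique $m$.
\end{prop}

\begin{proof}
Let $E$ be such a divisor. It is $T$-stable, and $T$ acts freely at its general point. By Lemma \ref{l:val}, $\nu_E$ restricts on $\C(X)^T$ to $\ord_F$ for some divisor $F$, and the generator of the canonical sheaf of $B^\circ$ has order zero along $F$. The valuation $\ord_F$ has a centre on $B$, and hence on $B^\circ$. Choose a chart $W$ meeting this centre, with units $u_j$ of weights $\lambda_j$, and put $b=\sum_j\nu_E(u_j)\xi_j\in N_\Q$.

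Any rational eigenfunction $f$ of weight $\lambda$ has a power $f^r$ equal to an invariant function $g$ times a monomial in the $u_j$. Thus
\begin{equation}\label{eq:nuE}
\nu_E(f)=\tfrac1r\ord_F(g)+\langle\lambda,b\rangle .
\end{equation}
If $b=0$, then $\nu_E\geq0$ on $\cO(\pi^{-1}W)$, and $E$ would meet $X^\circ$. So $b=ka$ with $a\in N^+$ and $0\neq k\in\Q$.

We now use homogeneity. The form
\[\gamma=\eta-\sum_j\mu_j\,d\log u_j\]
is invariant and horizontal, so it descends to a regular form on $\reg{W}$. By Theorem \ref{t:tools}(2) it is regular along $F$, and hence its pullback is regular along $E$. The form $\eta$ is regular along $E$ as well. So the residue of $\sum_j\mu_j\,d\log u_j$ along $E$ is zero. This residue is $\mu^b|_E$, and therefore $\ord_F(\mu^a)\geq1$.

It follows that $F$ has discrepancy at most $-1$ for the pair $(B^\circ,H_a)$. The pair is plt, so $F=H_a$. Since $\nu_a(u_j)=0$, equation \eqref{eq:nuE} now reads $\nu_E(f)=\nu_a(f)+k\langle\lambda,a\rangle$. As $a$ is primitive, $k\in\Z$.

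To find the sign of $k$, choose $\lambda$ close to the ray of $\theta$ and $f\in R_\lambda$ with $\nu_a(f)=0$. Then $f$ vanishes on the unstable locus, so $k\langle\lambda,a\rangle>0$. Hence $k>0$.

Let $m(a)$ be the largest $k$ that occurs for $a$, or $0$ if none does. As $X$ is normal, $R$ consists of the $f\in R^\circ$ with $\nu_E(f)\geq0$ for all these $E$. This is the ring \eqref{eq:cut}.
\end{proof}

\begin{lemma}\label{l:units}
Let $R$ be the cut of a homogeneous symplectic bundle by $m$. Then $R$ has a homogeneous unit of weight $\lambda$ if and only if $c(\lambda)=0$ and $\langle\lambda,a\rangle=0$ for all $a\in\supp m$.
\end{lemma}

\begin{proof}
Such a unit $f$ restricts to a unit on $Z$, so $c(\lambda)=0$. Neither $f$ nor $f^{-1}$ is divisible by any $\mu^a$ in $R^\circ$. By \eqref{eq:cut}, $\lambda$ is orthogonal to $\supp m$.

Conversely, if $c(\lambda)=0$, then $\cO(Z)$ has mutually inverse homogeneous elements of weights $\pm\lambda$. The $I$-adic graded pieces of $\cA_{\pm\lambda}$ are isomorphic to $\Sym^k\ft\otimes\cO_V$, and $H^1(V,\cO_V)=0$. So both elements lift to homogeneous elements of $\cA(V)=R^\circ$. The product of the lifts lies in $R^\circ_{0,0}=\C$, so it is $1$. If $\lambda$ is orthogonal to $\supp m$, the lifts lie in $R$.
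\end{proof}

A positively graded domain has only constant units. So the triple $(V,c,m)$ attached to a symplectic $T$-cone satisfies \eqref{eq:nd}, and is a reduction datum.

\section{Characteristic data for symplectic $T$-cones}\label{s:data}

It remains to build a cone from a datum. We first make the thickening algebraic.

\begin{prop}\label{p:algebraize}
Let $(V,c,m)$ be a reduction datum and $\cA$ its thickening. Choose a rational simplicial cone $\sigma\subset M_\R$, with $\theta$ in its interior, such that $c$ is ample on $\sigma\setminus\{0\}$ and $\supp m$ is nonnegative on $\sigma$. Then
\[A=\bigoplus_{\lambda\in\sigma\cap M}\cA_\lambda(V)\]
is a finitely generated domain. For each $\theta'\in M$ interior to $\sigma$, the $\theta'$-semistable locus $X^\circ\subset\Spec A$ is a homogeneous symplectic bundle whose completion along $\mu=0$ is $\cA$.
\end{prop}

\begin{proof}
By Lemma \ref{l:local}, the $I$-adic graded pieces of $\cA_\lambda$ are $\Sym^k\ft\otimes\cO(D(\lambda))$. For $\lambda\in\sigma$ they have no $H^1$, by Theorem \ref{t:mmp}(1). So $A_\lambda$ is a free graded $\Sym\ft$-module, bounded below in degree, with $A_\lambda/\mu A_\lambda=H^0(V,\cO(D(\lambda)))$. By Theorem \ref{t:mmp}(2), $\bar A=A/(\mu)$ is a finitely generated domain. Homogeneous lifts of its generators, together with $\mu$, generate $A$, by the graded Nakayama lemma in each weight. The associated graded ring of $A$ is $\bar A[\mu]$, so $A$ is a domain.

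The good quotient of $X^\circ$ is $B^\circ=\Proj\bigoplus_kA_{k\theta'}$. It is projective over $B=\Spec A_0$, and $A_0$ is positively graded. Let $s\in A_{k\theta'}$ be homogeneous, where $k>0$ and $c(k\theta')$ is Cartier, and suppose its image $\bar s\in\bar A$ is nonzero. By ampleness, $W=\{\bar s\neq0\}\subset V$ is affine, such sets cover $V$, and $\bar A[1/\bar s]=\cO(Z|_W)$. Comparing graded pieces gives $A[1/s]/I^r=\cA(W)/I^r$ for all $r$. So the zero scheme of $\mu$ in $X^\circ$ is $Z$, and the completion along it is $\cA$.

By Lemma \ref{l:local}, the completed local rings of $X^\circ$ at points of $Z$ are Poisson isomorphic to those of a symplectic variety. Consider the non-normal locus of $X^\circ$, the locus of non-rational singularities, the locus of infinite stabilizers, and the closure of the divisor in $\reg{X^\circ}$ on which the bracket degenerates. Each is closed, conical and $T$-stable, and misses $Z$. By Remark \ref{r:vertex}, each is empty. So $X^\circ$ is symplectic, by Theorem \ref{t:criterion}, and $B^\circ$ is a geometric quotient.

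The theorem on formal functions gives $\cO(B^\circ)=\cA_0(V)=A_0$. Since $A_0$ is free over $\Sym\ft$, we have $\dim B=\dim Y+n=\dim B^\circ$. Hence $B^\circ\to B$ is birational. Finally, $\mu$ is a moment map of degree one, so it is the moment map of Definition \ref{d:bundle}.
\end{proof}

\begin{prop}\label{p:exist}
Every reduction datum is the datum of a symplectic $T$-cone.
\end{prop}

\begin{proof}
Take $X^\circ$ as in Proposition \ref{p:algebraize}, and let $R\subset R^\circ=\cA(V)$ be its cut by $m$. The right side of \eqref{eq:cut} shows that $R$ does not depend on $\theta'$. Each $R_\lambda$ is nonzero, because $B^\circ$ is birational over an affine variety.

\smallskip\noindent{\bf Step 1: $R$ is normal and finitely generated.} Normality follows from the left side of \eqref{eq:cut}. On each closed chamber of the arrangement $\{a^\perp:a\in\supp m\}$ in $M_\R$, the exponents in \eqref{eq:cut} are linear in $\lambda$. So the parts of $R$ and of $R^\circ$ with weights in that chamber are isomorphic rings. The latter is finitely generated, by Proposition \ref{p:bundle}(1) and Theorem \ref{t:mmp}(2). There are finitely many chambers, so $R$ is finitely generated.

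Put $X=\Spec R$. For $\lambda\in\sigma$ we have $R_\lambda=A_\lambda$. Hence $R[1/s]=A[1/s]$ for $s\in A_{k\theta'}$ with $k>0$. Taking $\theta'$ close to the ray of $\theta$, we see that $X^\circ$ is the $\theta$-semistable locus of $X$.

\smallskip\noindent{\bf Step 2: $X$ is symplectic.} The ring $R$ is the intersection of the valuation rings of the prime divisors of $X^\circ$ and of the $\nu_{a,m(a)}$. The essential valuations of a Krull domain belong to every defining family, so each prime divisor of $X$ is one of these. By Lemma \ref{l:shear}, $\omega$ extends to a symplectic form on $\reg{X}$.

Let $\Omega$ be its top power, and let $E$ be an exceptional divisor of a $T$-equivariant resolution of $X$. Suppose that $\nu_E$ were trivial on $\C(X)^T$. Then it would equal $\langle\lambda,b\rangle$ on $R_\lambda\setminus\{0\}$ for some $b\neq0$, and so would be negative somewhere on $R$. This is impossible. So $\nu_E$ restricts to $e\cdot\ord_F$, where $F$ has a centre on $B$ and hence on $B^\circ$. As $B^\circ$ is canonical, Lemma \ref{l:val}(2) gives $\ord_E\Omega\geq e-1\geq0$. Thus $X$ is canonical, and Theorem \ref{t:criterion} applies.

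\smallskip\noindent{\bf Step 3: a twist of the grading is positive.} Choose finitely many nonconstant homogeneous generators of $R$. Suppose that a nonempty product of them has bidegree $(0,0)$. It is then a nonzero constant, so one of the generators is a unit. The weight of this generator is nonzero, because $R_0$ is positively graded. This contradicts \eqref{eq:nd} and Lemma \ref{l:units}.

So some rational linear function on $M_\R\times\R$ is positive on the bidegrees of all the generators. It is positive on the bidegree $(0,1)$ of $\mu$, and we scale it to take the value $1$ there. It then defines a positive grading that is a twist of the given one.

\smallskip
Thus $X$ is a symplectic $T$-cone. By construction its datum is $(V,c,m)$.
\end{proof}

We can now prove the main classification.
\\

\noindent{\bf Theorem \ref{t:main}.} The map $X\mapsto(V,c,m)$ is a bijection from isomorphism classes of symplectic $T$-cones to isomorphism classes of reduction data.

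\begin{proof}
Sections \ref{s:bundles} and \ref{s:walls} define the map, and nothing in its construction changes under a twist. The descriptions of $Y$, $V$ and $c$ in the introduction are those of Proposition \ref{p:bundle}(3). The map is surjective by Proposition \ref{p:exist}.

Suppose that $X$ and $X'$ have the same datum. After twisting the grading of $X'$, we may identify $Z$ with $Z'$ as graded $T$-varieties over $V$. By Proposition \ref{p:thick}, the two thickenings are isomorphic. By Proposition \ref{p:bundle}(4), $\cO(X^\circ)$ and $\cO(X'^\circ)$ are then isomorphic as bigraded Poisson algebras, compatibly with $\mu$. By Proposition \ref{p:walls} and \eqref{eq:cut}, this isomorphism carries $\cO(X)$ onto $\cO(X')$.
\end{proof}

\part{Classifying isolated singularities in dimension four}

Section \ref{s:one} translates reduction data over a surface into the language of root systems. Section \ref{s:iso} reads the singular locus and the local fundamental group of a four-dimensional cone from these data, and ends with examples.

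\section{Cones of complexity one}\label{s:one}

We use the classical theory of rational double points. A two-dimensional conical symplectic variety is a Kleinian singularity $Y=\C^2/\Gamma$, with $\Gamma\subset\mathrm{SL}_2(\C)$ finite. Its minimal resolution $\tilde Y$ has exceptional curves $C_i$ indexed by $\Delta$. Intersection numbers with these curves identify $\Cl(\tilde Y)=H^2(\tilde Y,\Z)$ with $\Lambda$, and the class of $C_i$ is $-\alpha_i$.

\begin{proof}[Proof of Corollary \ref{c:one}]
The projective crepant partial resolutions of $Y$ are the surfaces $V_J$ obtained from $\tilde Y$ by contracting the curves $C_j$, $j\in J$. The grading lifts to each of them. We have $\Cl(V_J)=\Lambda_J$, and every class is $\Q$-Cartier. The pullback of a real class to $\tilde Y$ is its representative orthogonal to the $\alpha_j$, $j\in J$. So a class is ample exactly when it is positive. An isomorphism of data induces a graded symplectic automorphism of $Y$, which acts on $J$ and $\Lambda$ by permuting the curves. Conversely, each such automorphism lifts to $\tilde Y$. Now apply Theorem \ref{t:main}.
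\end{proof}

\begin{lemma}\label{l:pi1V}
Let $U$ be the smooth locus of $V_J$. Then $H^2(U,\Z)=\Lambda_J$. Moreover, $U$ is simply connected if and only if $\Lambda_J$ is torsion free and, when $\Delta=E_8$, the set $J$ omits some vertex other than the trivalent one.
\end{lemma}

\begin{proof}
We have $U=\tilde Y\setminus\bigcup_{j\in J}C_j$, and the removed set has no first homology. So the long exact sequence of $(\tilde Y,U)$ gives $H^2(U,\Z)=\Lambda_J$.

The group $\pi_1(U)$ is the quotient of $\Gamma=\pi_1(Y\setminus\{0\})$ by the normal closure of the meridians of the $C_i$ with $i\notin J$. Its abelianization is dual to the torsion subgroup of $H^2(U,\Z)$. Unless $\Delta=E_8$, the group $\Gamma$ is solvable, and the claim follows.

For $E_8$, the group $\Lambda_J$ is always torsion free, and the only proper nontrivial normal subgroup of $\Gamma$ is its centre. In Mumford's presentation \cite{Mu}, the meridian of the trivalent curve generates the centre. The other meridians map to nontrivial powers of the standard generators of the $(2,3,5)$ triangle group. So each of them normally generates $\Gamma$.
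\end{proof}

\section{Isolated singularities}\label{s:iso}

From now on $T=\C^*$, $\theta=1$, and $X$ is a four-dimensional symplectic $T$-cone with data $(\Delta,J,L,m)$. Write $X^+=X^\circ$, and let $X^-$ be the semistable locus for $-1$. Part I applies to both. The complement of $X^+\cup X^-$ is the fixed locus of $T$.

\begin{lemma}\label{l:fourlocal}
\leavevmode
\begin{enumerate}
\item Every $x\in X$ with $\mu(x)\neq0$ lies in $X^+\cap X^-$.
\item Near a point $y\in Y\setminus\{0\}\subset B$, the variety $B$ is smooth, $\mu$ is a local coordinate, and $X$ is given over $B$ by $zz'=\mu^m$. Here $z$ has weight one and $X^+=\{z\neq0\}$.
\item $X^+$, $X^-$ and $Z$ are either all smooth or all singular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ be a fixed point. The symplectic leaf through $p$ is conical and $T$-stable, and $\mu$ restricts to a moment map on it. So the differential of $\mu$ along the leaf vanishes at $p$, and $\mu(p)=\Eu(\mu)(p)=0$. If $x$ is not in $X^+\cap X^-$, its orbit closure contains a fixed point, so $\mu(x)=0$.

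(2) The fibre of $B^\circ\to B$ over $y$ is a single smooth point of $V$. As $B$ is normal, $B^\circ\to B$ is an isomorphism near $y$. By Proposition \ref{p:bundle}(2), $B$ is smooth there, $\mu$ is a coordinate, and $X^+$ is locally a trivial $\C^*$-bundle, with fibre coordinate $z$. By \eqref{eq:cut}, $R$ is locally generated by $z$ and $z'=\mu^mz^{-1}$.

(3) If the singular locus of $X^\pm$ is nonempty, it meets $\mu=0$, by Remark \ref{r:vertex}. By the product structure in Proposition \ref{p:bundle}(2), it then also has points with $\mu\neq0$. By (1), such points lie in both $X^+$ and $X^-$. The same product structure shows that $X^+$ is smooth along $Z$ exactly when $Z$ is smooth.
\end{proof}

\begin{lemma}\label{l:retract}
If $X^+$ is smooth, the inclusion $Z\subset X^+$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
The subgroup $\R_{>0}\subset T$ acts freely and properly on $X^+$ and on $Z$. Dividing by it preserves homotopy types, and gives real analytic manifolds that are proper over $B$. They have the same fibre $\Phi$ over the vertex. This is a compact analytic subset, so in either manifold it is a deformation retract of a neighbourhood. Scaling by small positive real numbers preserves $\Phi$ and moves any compact set into that neighbourhood. Hence the homotopy groups of either manifold relative to $\Phi$ vanish.
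\end{proof}

\begin{proof}[Proof of Theorem \ref{t:beauville}]
(1) By Lemma \ref{l:fourlocal}(1), the fixed points other than the vertex lie over $Y\setminus\{0\}$. By Lemma \ref{l:fourlocal}(2), $X$ is smooth over $Y\setminus\{0\}$ exactly when $m\leq1$. So Lemma \ref{l:fourlocal}(3) shows that $X\setminus\{0\}$ is smooth if and only if $m\leq1$ and $Z$ is smooth.

The variety $Z$ is smooth over the smooth locus of $V_J$. A singular point of $V_J$ corresponds to a component of $J$, and is analytically $\C^2/\Gamma'$. Over it, $Z$ is locally $(\C^2\times\C^*)/\Gamma'$, where $\Gamma'$ acts on $\C^*$ by the character given by the local class of $L$. As $\Gamma'$ contains no reflections, this quotient is smooth exactly when the character is faithful. That means that $\Gamma'$ is cyclic and $L$ generates the local class group. The component is then a chain $j_1,\ldots,j_r$. Its class group is $\Z/(r+1)$, and the class of $L$ is $\sum_kk\,(L,\alpha_{j_k})$.

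(2) Let $U$ be the smooth locus of $V_J$. The open set $Z|_U$ is big in the smooth variety $Z$, so $\pi_1(X^+)=\pi_1(Z|_U)$ by Lemma \ref{l:retract}. Since $Z|_U$ is a principal $\C^*$-bundle with Chern class $\pm L$, there is an exact sequence
\begin{equation}\label{eq:homotopy}
\pi_2(U)\xrightarrow{\ \pm L\ }\Z\longrightarrow\pi_1(X^+)\longrightarrow\pi_1(U)\longrightarrow1 .
\end{equation}
Here the generator of $\Z$ maps to the class of a circle orbit.

If $m=0$, then $X^+$ is big in $X$ by Proposition \ref{p:walls}, so $\pi_1(X\setminus\{0\})=\pi_1(X^+)$. When $U$ is simply connected, $H^2(U,\Z)=\operatorname{Hom}(\pi_2(U),\Z)$. So \eqref{eq:homotopy} shows that $\pi_1(X^+)$ is trivial exactly when $U$ is simply connected and $L$ is primitive.

If $m=1$, the complement of $X^+$ contains exactly one prime divisor. It is $\{z=0\}$ in the model of Lemma \ref{l:fourlocal}(2). Its meridian $(z,z')=(\epsilon e^{it},\epsilon)$ is homotopic in $X^+$ to the circle orbit $(\epsilon e^{it},0)$. Hence $\pi_1(X\setminus\{0\})=\pi_1(U)$.

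In both cases Lemma \ref{l:pi1V} finishes the proof. The case $J=\Delta=E_8$ does not arise, because $J$ is a union of chains.
\end{proof}

We close with two examples.

\begin{ex}
Take $\Delta=A_1$ and $J=\emptyset$, so that $V=T^*\mathbb P^1$ and $L$ is a positive integer. For $m=0$, the cone is $\C^4/\Z_L$, where $\C^4$ has weights $(1,1,-1,-1)$ and $\Z_L$ is the subgroup of order $L$. Its local fundamental group is trivial only for $L=1$, as the theorem predicts. For $m=1$, the singularity is isolated and has trivial local fundamental group for every $L$.
\end{ex}

\begin{ex}
Let $\Delta$ be of type $D$ or $E$, and take $J=\emptyset$. Each strictly dominant weight $L$ gives an isolated four-dimensional symplectic singularity with trivial local fundamental group for $m=1$. Each primitive one gives another for $m=0$. As $\C^*$-cones, these are pairwise non-isomorphic, apart from diagram symmetries.

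In none of them does the action extend to a symplectic action of a rank two torus $T'$ preserving the grading. Indeed, no positive-dimensional subgroup of $T'$ could fix the divisor $Z$ pointwise, by Lemma \ref{l:free}. So $T'/T$ would act nontrivially on $Y$, which is impossible when $\Gamma$ is not cyclic.

We expect the members with $m=0$ to be the cones associated with the quaternion-K\"ahler quotients of Galicki and Nitta \cite{GN}. We neither prove nor use this.
\end{ex}

\appendix

\section{Invariant valuations}\label{app:val}

The following computation is standard in the theory of varieties with torus action; compare \cite{AH,LS}. Let $T$ act effectively on a variety $X$, and put $K=\C(X)^T$. Choose a homomorphism $\lambda\mapsto z^\lambda\in\C(X)^\times$ with $z^\lambda$ of weight $\lambda$. Let $z_1,\ldots,z_n$ be its values on a basis of $M$. Then $\C(X)=K(z_1,\ldots,z_n)$. Any nonzero invariant rational top form can be written
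\[\Omega=\Omega_K\wedge d\log z_1\wedge\cdots\wedge d\log z_n,\]
where $\Omega_K$ is a top form of $K$. Up to sign, $\Omega_K$ is the contraction of $\Omega$ with the dual basis of $N$.

\begin{lemma}\label{l:val}
Let $E$ be a $T$-stable prime divisor on a normal $T$-variety that is equivariantly birational to $X$. Define $b\in N$ by $\langle\lambda,b\rangle=\nu_E(z^\lambda)$.
\begin{enumerate}
\item If $\nu_E$ is trivial on $K$, then $b$ is primitive, $\ord_E\Omega=-1$, and general points of $E$ have infinite stabilizer. Every primitive $b$ arises in this way.
\item Otherwise $\nu_E|_K=e\cdot\ord_F$ for an integer $e\geq1$ and a prime divisor $F$ on a model of $K$. In this case general points of $E$ have stabilizer of order $e$, and
\[\ord_E\Omega+1=e\,(\ord_F\Omega_K+1).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The subspaces $\{\nu_E\geq r\}$ of $\bigoplus_\lambda Kz^\lambda$ are $T$-stable, and hence graded. So
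\[\nu_E\Big(\sum_\lambda f_\lambda z^\lambda\Big)=\min_\lambda\big(\nu_E(f_\lambda)+\langle\lambda,b\rangle\big).\]
By Abhyankar's inequality and Zariski's lemma \cite[Lemma 2.45]{KM}, the restriction of a divisorial valuation to a subfield is trivial or a multiple of a divisorial valuation.

In case (1), $E$ is the boundary divisor of the toric variety over $K$ with ray $b$. All the claims follow from this.

In case (2), choose a smooth model $S$ of $K$ on which $F$ is smooth with equation $f$. The displayed formula says that $\nu_E$ is the monomial valuation in $(f,z_1,\ldots,z_n)$ with primitive weight vector $(e,b)$. So $E$ is the boundary divisor in the pullback, along $f:S\to\C$, of the toric variety of $\C^*\times T$ with ray $(e,b)$. Near the generic point of $F$ we have $\Omega_K=f^{\ord_F\Omega_K+1}\,\Omega'$, where $\Omega'$ generates the top forms with a logarithmic pole along $F$. The form $\Omega'\wedge d\log z_1\wedge\cdots\wedge d\log z_n$ has a simple pole along $E$, and $\nu_E(f)=e$. This gives the formula. The general stabilizer is the intersection of $T$ with the one-parameter subgroup $(e,b)$ of $\C^*\times T$, which has order $e$.
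\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} K.~Altmann and J.~Hausen, Polyhedral divisors and algebraic torus actions, Math. Ann. 334 (2006).

\bibitem{AP} M.~Arbo and N.~Proudfoot, Hypertoric varieties and zonotopal tilings, arXiv:1511.09138.

\bibitem{Be} A.~Beauville, Symplectic singularities, Invent. Math. 139 (2000).

\bibitem{BBFJLS} G.~Bellamy, C.~Bonnaf\'e, B.~Fu, D.~Juteau, P.~Levy and E.~Sommers, A new family of isolated symplectic singularities with trivial local fundamental group, Proc. Lond. Math. Soc. 126 (2023).

\bibitem{BG} G.~Bellamy and T.~Gannon, Crepant partial resolutions of the nilpotent cone via Hamiltonian reduction, arXiv:2608.25994.

\bibitem{Ber} C.~Berry, A new addition to the zoo of isolated symplectic singularities, arXiv:2505.24524.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).

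\bibitem{BLSS} A.~Bourget, Q.~Lamouret, S.~M.~Soys\"uren and M.~Sperling, Classifying isolated symplectic singularities via 3d $\mathcal N=4$ Coulomb branches, arXiv:2504.05373.

\bibitem{Bo} J.-F.~Boutot, Singularit\'es rationnelles et quotients par les groupes r\'eductifs, Invent. Math. 88 (1987).

\bibitem{DS} A.~Dancer and A.~Swann, Modifying hyperk\"ahler manifolds with circle symmetry, Asian J. Math. 10 (2006).

\bibitem{De} T.~Delzant, Hamiltoniens p\'eriodiques et images convexes de l'application moment, Bull. Soc. Math. France 116 (1988).

\bibitem{GN} K.~Galicki and T.~Nitta, Nonzero scalar curvature generalizations of the ALE hyperk\"ahler metrics, J. Math. Phys. 33 (1992).

\bibitem{Ga} T.~Gannon, Proof of the Ginzburg--Kazhdan conjecture, Adv. Math. 448 (2024).

\bibitem{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell, Differential forms on log canonical spaces, Publ. Math. IH\'ES 114 (2011).

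\bibitem{Ka1} D.~Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).

\bibitem{Ka2} D.~Kaledin, Derived equivalences by quantization, Geom. Funct. Anal. 17 (2008).

\bibitem{KV} D.~Kaledin and M.~Verbitsky, Period map for non-compact holomorphically symplectic manifolds, Geom. Funct. Anal. 12 (2002).

\bibitem{KL} Y.~Karshon and E.~Lerman, Non-compact symplectic toric manifolds, SIGMA 11 (2015).

\bibitem{KT} Y.~Karshon and S.~Tolman, Classification of Hamiltonian torus actions with two-dimensional quotients, Geom. Topol. 18 (2014).

\bibitem{KMM} Y.~Kawamata, K.~Matsuda and K.~Matsuki, Introduction to the minimal model problem, Adv. Stud. Pure Math. 10 (1987).

\bibitem{KM} J.~Koll\'ar and S.~Mori, Birational geometry of algebraic varieties, Cambridge University Press, 1998.

\bibitem{LS} A.~Liendo and H.~S\"u\ss, Normal singularities with torus actions, Tohoku Math. J. 65 (2013).

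\bibitem{Lo} I.~Losev, Classification of multiplicity free Hamiltonian actions of algebraic tori on Stein manifolds, J. Symplectic Geom. 7 (2009).

\bibitem{Mu} D.~Mumford, The topology of normal singularities of an algebraic surface and a criterion for simplicity, Publ. Math. IH\'ES 9 (1961).

\bibitem{NaExt} Y.~Namikawa, Extension of 2-forms and symplectic varieties, J. Reine Angew. Math. 539 (2001).

\bibitem{NaFlops} Y.~Namikawa, Flops and Poisson deformations of symplectic varieties, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem{NaIso} Y.~Namikawa, A remark on isolated symplectic singularities with trivial local fundamental group, arXiv:2309.13877.

\bibitem{NaI} Y.~Namikawa, Towards a characterization of toric hyperk\"ahler varieties among symplectic singularities, arXiv:2408.03012.

\bibitem{NaII} Y.~Namikawa, Towards a characterization of toric hyperk\"ahler varieties among symplectic singularities II, arXiv:2603.27454.

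\bibitem{Od} Y.~Odaka, Symplectic singularity as hyperK\"ahler cone, arXiv:2610.35510.

\bibitem{Wo} S.~Wolbert, Symplectic toric stratified spaces with isolated singularities, arXiv preprint, 2015.

\bibitem{XZ} C.~Xu, Z.~Zhuang and H.~Guenancia, Stable degeneration, non-degenerate forms, and Kaledin's conjecture, arXiv:2606.02401.

\end{thebibliography}

\end{document}
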